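\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sthree}{\mathfrak S_3}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fer}{f_{\mathrm{Fer}}}
\newcommand{\dih}{f_{\mathrm{dih}}}

\begin{document}

\title[Quintic fourfolds with a decomposition of the diagonal]
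{Smooth quintic fourfolds with an\\ integral decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth quintic hypersurfaces in $\P^5$ that admit an
integral Chow decomposition of the diagonal. More generally, we show that a
smooth complex quintic of dimension $n\geq 1$ with this property exists if
and only if $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sIntro}

It is a long-standing problem to decide whether a smooth complex hypersurface
of degree at least four can be stably rational. A smooth projective stably
rational variety $X$ has a \emph{decomposition of the diagonal}, that is, an
equality
\[
\Delta_X = X\times x+\Gamma \quad\text{in } \CH_{\dim X}(X\times X)
\]
with $x\in X$ a point and $\Gamma$ an integral cycle supported on $D\times X$
for a divisor $D\subset X$. The specialization method of Voisin \cite{V1} and
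Colliot-Th\'el\`ene--Pirutka \cite{CTP} rules out such a decomposition for
many very general hypersurfaces, see Totaro \cite{To} and Schreieder
\cite{Sch}. By recent work of Hotchkiss \cite{Ho} and of B\"ohning, Graf von
Bothmer, Pirutka and Zhang \cite{BBPZ}, it does so in every degree $d\geq4$
and every positive dimension.

\medskip

Much less is known about special smooth hypersurfaces. Voisin \cite{V2} and
Colliot-Th\'el\`ene \cite{CT} found many smooth cubics with a decomposition of
the diagonal. In higher degree, it is shown in \cite{SA} that the Fermat
hypersurface of prime degree $d$ and dimension $n$ has one if $n\geq 2d-4$.
For quintics this means $n\geq6$, whereas the Fano range begins at $n=4$.
The extreme case is that of Fano index one.

\begin{question}
\label{qMain}
Can a smooth hypersurface of degree $d\geq4$ in $\P^d$ have a decomposition
of the diagonal?
\end{question}

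We show that the answer is yes, and we determine the dimensions that occur
for quintics. Call a form \emph{nondegenerate} if its partial derivatives
have no common zero other than the origin. For a binary form this means that
its roots are distinct.

\begin{theorem}
\label{tMain}
There is a set $\Sigma$ of nondegenerate binary quintic forms, dense in the
space of all complex binary quintics for the Euclidean topology, with the
following property. Let $n\geq4$, let $f_1,f_2,f_3\in\Sigma$, and let $h$ be
any nondegenerate quintic form in $n-4$ variables, with $h=0$ if $n=4$. Then
the smooth hypersurface
\begin{equation}
\label{eX}
f_1(x_1,y_1)+f_2(x_2,y_2)+f_3(x_3,y_3)+h(z_1,\dots,z_{n-4})=0
\end{equation}
in $\P^{n+1}$ has a decomposition of the diagonal.

In particular, a smooth complex quintic hypersurface of dimension $n\geq1$
with a decomposition of the diagonal exists if and only if $n\geq4$.
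\end{theorem}

\noindent
Section \ref{sCycles} collects the facts about zero-cycles that we need.
In Section \ref{sTwo} we treat two hypersurfaces with many automorphisms, and
in Section \ref{sHodge} we define $\Sigma$ and prove the theorem.

\medskip

Every smooth quintic fourfold is birationally superrigid, hence irrational,
by a theorem of Pukhlikov \cite{Pu}. Theorem \ref{tMain} shows that the
diagonal cannot be used to prove that all of them are stably irrational.
Neither can unramified cohomology, with coefficients in any cycle module and
over any extension of $\C$, by Merkurjev's theorem \cite{Me}. To our
knowledge these are the first examples for Question \ref{qMain}. We do not
decide whether they are stably rational.

\medskip

The proof goes one prime at a time. By a theorem of Roitman, $120\Delta_X$
decomposes for every smooth Fano quintic $X$, so only the primes $2$, $3$ and
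$5$ matter. If all $f_j$ equal
\[
\fer=x^5+y^5,
\]
a group of order $5^5$ removes the primes $2$ and $3$. If all $f_j$ equal
\[
\dih=xy(x^3+y^3),
\]
a group of order $6^3$ removes the prime $5$. To combine these two facts, we
show that the problem at a prime $\ell$ depends on $f_j$ only through the
Jacobian of the curve $u^5=f_j(x,y)$, up to $\mu_5$-equivariant isogenies of
degree prime to $\ell$. The Hodge structures of the curves attached to $\fer$
and $\dih$ decompose over $\Q$ into the same pieces. Over $\Z$ the
decomposition holds away from $5$ in the first case, and away from $3$ in the
second. The set $\Sigma$ consists of the forms for which such a decomposition
holds at $2$, $3$ and $5$ simultaneously.

\medskip

Several ingredients are classical. The study of sums of forms in separate
variables through cyclic covers goes back to Shioda and Katsura \cite{SK}.
It was applied to universal $\CH_0$-triviality of cubics in \cite{V2} and
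\cite{CT}. The lemmas of Section \ref{sCycles} are elementary instances of
the formalism of birational motives of Kahn and Sujatha \cite{KS}. The
periods of the curves $u^5=f(x,y)$ were studied by Shimura \cite{Sh} and by
Deligne and Mostow \cite{DM}, and de Jong and Noot \cite{dJN} used this
family to produce infinitely many Jacobians with complex multiplication.
Proposition \ref{pDense} adds a congruence condition to that construction.

\section{Zero-cycles, fibrations and isogenies}
\label{sCycles}

Varieties are irreducible, and they are defined over $\C$ unless another
field is named. We write $A_0$ for the subgroup of $\CH_0$ of classes of
degree zero, and $\Z_{(\ell)}$ for the localization of $\Z$ at a prime $\ell$.

\begin{definition}
\label{dTor}
Let $Z$ be a smooth projective geometrically integral variety over a field
$F$, and let $\delta_Z\in\CH_0(Z_{F(Z)})$ be the class of its generic point.
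The \emph{torsion order} $\Tor_F(Z)$ is the order of $\delta_Z$ in the
cokernel of $\CH_0(Z)\to\CH_0(Z_{F(Z)})$. For $F=\C$ we omit the subscript.
\end{definition}

We refer to \cite{CL} for this notion. For a smooth projective complex
variety $Y$, the number $\Tor(Y)$ is the least positive integer that kills
$A_0(Y_L)$ for all fields $L\supset\C$, and it is infinite if there is no
such integer. It is a stable birational invariant, and $\Tor(Y)=1$ if and only
if $Y$ has a decomposition of the diagonal. We will use the following bound
for conics, cubic surfaces and quintics.

\begin{theorem}[Roitman \cite{Ro}, see {\cite{CL}}]
\label{tRoitman}
Let $Z\subset\P^r_F$ be a smooth hypersurface of degree $d$, with
$2\leq d\leq r$, over any field $F$. Then $\Tor_F(Z)$ divides $d!$.
\end{theorem}

\begin{definition}
\label{dTrivial}
A complex variety is \emph{$\ell$-trivial} if a smooth projective birational
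model $Y$ of it has finite torsion order prime to $\ell$. Equivalently,
$A_0(Y_L)\otimes\Z_{(\ell)}=0$ for all fields $L\supset\C$.
\end{definition}

A projective hypersurface $X$ is $\ell$-trivial if and only if its affine cone
is, since the cone is birational to $X\times\P^1$. For a finite group $H$ we
put $N_H=\sum_{s\in H}s\in\Z[H]$.

\begin{lemma}
\label{lNorm}
Let a finite group $G$ act faithfully on an affine variety $V$, and let
$\mathcal H$ be a set of subgroups of $G$. Suppose that $V/H$ is $\ell$-trivial
for all $H\in\mathcal H$, and that the left ideal of $\Z[G]$ generated by the
$N_H$, $H\in\mathcal H$, contains an integer prime to $\ell$. Then $V$ is
$\ell$-trivial.
\end{lemma}

\begin{proof}
Let $Y$ be a $G$-equivariant smooth projective model of $V$. It suffices to
show that each $N_H$ kills $A_0(Y_L)\otimes\Z_{(\ell)}$. Let $W$ be a smooth
projective model of $V/H$, and let $\Gamma\subset Y\times W$ be the closure of
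the graph of the quotient map. Choose a dense $H$-stable open set $U\subset Y$
on which $H$ acts freely, and such that $U/H$ is open in $W$. On zero-cycles
supported in $U_L$ we have $\Gamma^*\Gamma_*=N_H$. These cycles generate
$\CH_0(Y_L)$ by the moving lemma. Hence the action of $N_H$ on
$A_0(Y_L)\otimes\Z_{(\ell)}$ factors through $A_0(W_L)\otimes\Z_{(\ell)}=0$.
\end{proof}

Now let $F=\C(\P^m)$, and let $Z$ be a smooth projective geometrically
integral variety over $F$. By resolution of singularities, $Z$ is the generic
fiber of a morphism $Y\to\P^m$ with $Y$ smooth and projective over $\C$. We
call $Y$ a \emph{total space} of $Z$. For a field $L\supset F$, the variety
$Z_L=Z\times_FL$ is the fiber of $Y_L=Y\times_\C L\to\P^m_L$ over an
$L$-point. This gives a push-forward map
\[
i:\CH_0(Z_L)\longrightarrow\CH_0(Y_L),
\]
which preserves degrees and commutes with extension of $L$. For
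$L=F(Z)=\C(Y)$ it has two properties:
\begin{equation}
\label{eTotal}
i(\delta_Z)=\delta_Y,\qquad
i(b_L)\in\operatorname{im}\bigl(\CH_0(Y)\to\CH_0(Y_L)\bigr)
\quad\text{for all } b\in\CH_0(Z).
\end{equation}
The first is clear. For the second, note that $i(b_L)$ comes from
$\CH_0(Y_F)$, and that $\CH_0(Y)\simeq\CH_m(Y\times\A^m)\to\CH_0(Y_F)$ is
surjective. The next lemma follows at once from \eqref{eTotal}.

\begin{lemma}
\label{lFibration}
If $\Tor_F(Z)$ is finite, then $\Tor(Y)$ divides $\Tor_F(Z)$. \qed
\end{lemma}

For a nondegenerate binary quintic $f$, let $C_f\subset\P^2$ be the smooth
curve $u^5=f(x,y)$ and let $J_f$ be its Jacobian. Put $\zeta=e^{2\pi i/5}$.
The automorphism $\sigma:u\mapsto\zeta u$ acts on $C_f$ and on $J_f$.

\begin{proposition}
\label{pIsogeny}
Let $f$ and $f'$ be nondegenerate binary quintics, and let $g$ be a
nondegenerate quintic form in $m\geq1$ further variables. Suppose that there
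is a $\sigma$-equivariant isogeny $J_f\to J_{f'}$ of degree prime to $\ell$.
If the hypersurface $f'+g=0$ is $\ell$-trivial, then so is the hypersurface
$f+g=0$.
\end{proposition}

\begin{proof}
Let $F$ be the field of rational functions in the variables of $g$, and put
$c=-g\in F^*$. Consider the smooth plane curves
\[
Z:\ f(x,y)=cu^5,\qquad Z':\ f'(x,y)=cu^5
\]
over $F$. Both have $F$-points on the line $u=0$; we fix one such point
$o\in Z(F)$. Let $Y$ and $Y'$ be total spaces of $Z$ and $Z'$, with
push-forward maps $i$ and $i'$. Setting $u=1$ shows that they are birational
to the affine cones $f+g=0$ and $f'+g=0$. Thus $N=\Tor(Y')$ is finite and
prime to $\ell$.

Let $\varphi:J_f\to J_{f'}$ be the given isogeny, $e$ its degree, and
$\psi:J_{f'}\to J_f$ the isogeny with $\psi\varphi=e$. It is also equivariant.
Choose $\gamma\in\overline F$ with $\gamma^5=c$. The map
$(x:y:u)\mapsto(x:y:\gamma u)$ identifies $Z$ with $C_f$, and $Z'$ with
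$C_{f'}$, over $\overline F$. A Galois automorphism taking $\gamma$ to
$\zeta^k\gamma$ changes both identifications by $\sigma^k$. Since $\varphi$
and $\psi$ are defined over $\C$ and commute with $\sigma$, they descend to
isogenies over $F$ between the Jacobians of $Z$ and $Z'$. We denote these by
the same letters.

Both curves have rational points. Hence the $L$-points of their Jacobians are
$A_0(Z_L)$ and $A_0(Z'_L)$ for every field $L\supset F$, and $\psi$ is induced
by a divisor $\Psi$ on $Z'\times_FZ$, see \cite[\S6]{Mi}. We may drop the
components of $\Psi$ that do not dominate $Z'$, because they act as zero.
Let $\overline\Psi$ be the closure of $\Psi$ in $Y'\times Y$, taken with the
same multiplicities. Each of its components is finite and flat over an open
subset of $Y'$ containing $Z'$, so it acts on a closed point of $Z'_L$ by
taking the fiber and pushing it forward. Therefore
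\[
i\circ\psi=\overline\Psi_*\circ i'\quad\text{on } A_0(Z'_L).
\]

Take $L=F(Z)$ and $\xi=\varphi(\delta_Z-o_L)\in A_0(Z'_L)$. The class
$i'(\xi)$ lies in $A_0(Y'_L)$ and is killed by $N$. We get
\[
Ne\,\bigl(\delta_Y-i(o_L)\bigr)=N\,i(\psi(\xi))
=\overline\Psi_*\bigl(N\,i'(\xi)\bigr)=0 .
\]
By \eqref{eTotal}, $\Tor(Y)$ divides $Ne$, which is prime to $\ell$.
\end{proof}

\section{Two symmetric quintics}
\label{sTwo}

Fix $n\geq4$ and $h$ as in Theorem \ref{tMain}. For nondegenerate binary
quintics $f_1,f_2,f_3$, we write $X(f_1,f_2,f_3)$ for the hypersurface
\eqref{eX}. It is smooth, because a sum of nondegenerate forms in separate
variables is nondegenerate.

\begin{proposition}
\label{pFermat}
The hypersurface $X(\fer,\fer,\fer)$ is $\ell$-trivial for all $\ell\neq5$.
\end{proposition}

\begin{proof}
After renaming the variables, the affine cone $V\subset\A^5\times\A^{n-3}$
is given by
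\[
t_1^5+\dots+t_5^5+g=0,
\]
where $g$ is a nonzero form in the remaining $n-3$ variables. The group
$G=\mu_5^5$ acts by scaling the $t_i$. Let $\mathcal H$ be the set of its
subgroups of index $5$. There are $781$ of them, and each nontrivial element
of $G$ lies in $156$. Thus
\[
\sum_{H\in\mathcal H}N_H=625+156\,N_G .
\]
Since $N_G$ is a multiple of every $N_H$, the ideal generated by the $N_H$
contains $625$. By Lemma \ref{lNorm} it suffices to prove that each $V/H$ is
rational.

Write $H$ as the kernel of a character
$(\varepsilon_i)\mapsto\prod\varepsilon_i^{a_i}$. Two of the six partial sums
$0,\ a_1,\ a_1+a_2,\dots,\ a_1+\dots+a_5$ agree modulo $5$. So there is a
nonempty set $I\subset\{1,\dots,5\}$ with $\sum_{i\in I}a_i\equiv0\bmod5$.
Let $T=\Gm^5$, and let $S\subset T$ be the subtorus given by $t_i=\lambda$ for
$i\in I$ and $t_i=1$ for $i\notin I$. By the choice of $I$ we have
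$S\cap H=\mu_5$. The image $\overline S$ of $S$ in the torus $T/H$ is
therefore a subtorus with coordinate $s=\lambda^5$.

Choose a splitting $T/H=\overline S\times T'$. The functions $t_i^5$ are
characters of $T/H$. They have the form $s\chi_i$ for $i\in I$ and $\chi_i$
for $i\notin I$, with $\chi_i$ a character of $T'$. A dense open subset of
$V/H$ is thus given in $\overline S\times T'\times\A^{n-3}$ by
\[
s\sum_{i\in I}\chi_i+\Bigl(g+\sum_{i\notin I}\chi_i\Bigr)=0 .
\]
This equation is linear in $s$ and both coefficients are nonzero. Hence $V/H$
is birational to $T'\times\A^{n-3}$.
\end{proof}

\begin{proposition}
\label{pDihedral}
The hypersurface $X(\dih,\dih,\dih)$ is $\ell$-trivial for all $\ell\geq5$.
\end{proposition}

\begin{proof}
Let $\omega$ be a primitive cube root of unity. The form $\dih=xy(x^3+y^3)$ is
invariant under the group $\Sthree$ generated by
\[
\rho(x,y)=(\omega x,\omega^{-1}y),\qquad \tau(x,y)=(y,x).
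\]
Hence $G=\Sthree\times\Sthree\times\Sthree$ acts on the affine cone $V$. The
sum of the elements $N_H$ over the four subgroups $H\subset\Sthree$ of prime
order equals $3+N_{\Sthree}$. So the left ideal they generate contains $3$.
It follows that $27$ lies in the left ideal of $\Z[G]$ generated by the $N_H$
with $H=H_1\times H_2\times H_3$ and all $H_j$ of prime order. By Lemma
\ref{lNorm}, it suffices to show that these quotients $V/H$ are
$\ell$-trivial. Conjugate subgroups have isomorphic quotients, so we may assume
that each $H_j$ is $\langle\rho\rangle$ or $\langle\tau\rangle$.

For both of these groups, the field of invariants in $\C(x,y)$ is $\C(b,w)$,
where $w=xy$ and $b$ is as follows:
\[
\begin{array}{c|c|c|c}
\text{group} & b & \dih & \text{critical values as a polynomial in } w\\
\hline
\langle\rho\rangle & x^2/y & bw^2+b^{-1}w^3 & 0,\ \ 4b^5/27\\
\langle\tau\rangle & x+y & b^3w-3bw^2 & b^5/12
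\end{array}
\]
Consequently $V/H$ is birational to the hypersurface
\begin{equation}
\label{eQuotient}
p_1(b_1,w_1)+p_2(b_2,w_2)+p_3(b_3,w_3)+h(z)=0,
\end{equation}
where $p_j$ is the entry of the third column that corresponds to $H_j$.
Put $F=\C(b_1,b_2,b_3,z_1,\dots,z_{n-4})$. After renumbering we may assume
$H_1=H_2$, and there are two cases.

\medskip

\textbf{Case 1:} $H_1=H_2=\langle\tau\rangle$. With $v_j=w_j-b_j^2/6$,
equation \eqref{eQuotient} becomes
\[
3b_1v_1^2+3b_2v_2^2=\tfrac1{12}(b_1^5+b_2^5)+p_3(b_3,w_3)+h(z).
\]
The right-hand side is nonzero, so this defines a smooth conic over the
rational function field $F(w_3)$. By Theorem \ref{tRoitman} and Lemma
\ref{lFibration}, a smooth projective model of $V/H$ has torsion order
dividing $2$.

\medskip

\textbf{Case 2:} $H_1=H_2=\langle\rho\rangle$. Homogenizing \eqref{eQuotient}
in $w_1,w_2,w_3$ with a new variable $w_0$ gives a cubic surface
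$Z\subset\P^3_F$.

The surface $Z$ is smooth along $w_0=0$. Indeed, on this plane the vanishing
of the derivatives with respect to $w_1$ and $w_2$ forces $w_1=w_2=0$. At the
remaining point, the derivative with respect to $w_3$ is nonzero if
$H_3=\langle\rho\rangle$, and the derivative with respect to $w_0$ is nonzero
if $H_3=\langle\tau\rangle$.

A geometric singular point with $w_0=1$ gives critical values $\gamma_j$ of
the $p_j$ with
\[
\gamma_1+\gamma_2+\gamma_3+h(z)=0.
\]
The $b_j$ are algebraically independent over $\C(z_1,\dots,z_{n-4})$. By the
table, this relation is possible only if $H_3=\langle\rho\rangle$ and $h=0$.
In that situation \eqref{eQuotient} reads
\[
\sum_jb_jw_j^2+\sum_jb_j^{-1}w_j^3=0 .
\]
This is an irreducible cubic with a double point at the origin, and projection
from that point shows that $V/H$ is rational. In every other situation $Z$ is a
smooth cubic surface over $F$. By Theorem \ref{tRoitman} and Lemma
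\ref{lFibration}, a smooth projective model of $V/H$ then has torsion order
dividing $6$.
\end{proof}

\section{Integral Hodge structures on cyclic quintic curves}
\label{sHodge}

Let $K=\Q(\zeta)$ and $\OO=\Z[\zeta]$. Recall that $\OO$ is a principal ideal
domain. For a nondegenerate binary quintic $f$, put $\Lambda_f=H^1(C_f,\Z)$.
Since $C_f/\langle\sigma\rangle=\P^1$, letting $\zeta$ act as $\sigma^*$
makes $\Lambda_f$ an $\OO$-module. It is free of rank $3$, because $C_f$ has
genus $6$.

By an \emph{$\OO$-Hodge structure} we mean a free $\OO$-module $M$ of finite
rank with an $\OO$-stable Hodge decomposition
$M\otimes_\Z\C=M^{1,0}\oplus M^{0,1}$. For $k=1,\dots,4$, let
$M_k\subset M\otimes_\Z\C$ be the subspace on which $\zeta\in\OO$ acts as the
scalar $\zeta^k$. Complex conjugation exchanges $M_k$ and $M_{5-k}$. The
\emph{type} of $M$ is $(\dim M_1^{1,0},\dots,\dim M_4^{1,0})$.

A basis of $H^{1,0}(C_f)$ is given by the forms
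\begin{equation}
\label{eForms}
x^ay^bu^c\,\frac{x\,dy-y\,dx}{u^4},\qquad a+b+c=2,
\end{equation}
and $\sigma^*$ multiplies such a form by $\zeta^{c+1}$. Thus $\Lambda_f$ has
type $(3,2,1,0)$.

Let $A$ and $B$ be the $\OO$-Hodge structures on $\OO$ of types $(1,0,1,0)$
and $(1,1,0,0)$. Every $\OO$-Hodge structure of type $(1,0,1,0)$ is isomorphic
to $A$, and every one of type $(2,2,0,0)$ is isomorphic to $B^2$. Indeed, in
both cases the module is free and each $M_k$ lies entirely in $M^{1,0}$ or
entirely in $M^{0,1}$.

\begin{definition}
\label{dSplit}
The form $f$ is \emph{split at $\ell$} if $\Lambda_f$ contains an
$\OO$-Hodge substructure isomorphic to $A\oplus B^2$ whose index is prime to
$\ell$. We let $\Sigma$ be the set of nondegenerate binary quintics that are
split at each of the primes $2$, $3$ and $5$.
\end{definition}

\begin{lemma}
\label{lSplitIsogeny}
If $f$ and $f'$ are split at $\ell$, there is a $\sigma$-equivariant isogeny
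$J_f\to J_{f'}$ of degree prime to $\ell$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\alpha'$ be the embeddings of $A\oplus B^2$ in $\Lambda_f$
and $\Lambda_{f'}$, and let $e$ be the index of the image of $\alpha'$. Then
$e\,\alpha\circ(\alpha')^{-1}$ is an $\OO$-linear morphism of Hodge structures
$\Lambda_{f'}\to\Lambda_f$. Its cokernel is finite of order prime to $\ell$.
Hence it is the pull-back under an isogeny of the required kind.
\end{proof}

\begin{lemma}
\label{lExamples}
The form $\fer$ is split at every $\ell\neq5$, and the form $\dih$ is split at
every $\ell\neq3$.
\end{lemma}

\begin{proof}
Put $q=5$ if $f=\fer$ and $q=3$ if $f=\dih$, and let $\varepsilon$ be a
primitive $q$-th root of unity. In both cases
\[
r(x:y:u)=(\varepsilon x:\varepsilon^{-1}y:u)
\]
is an automorphism of $C_f$ of order $q$ that commutes with $\sigma$. The
sublattices
\[
\Lambda'=\ker(r^*-1),\qquad
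\Lambda''=\ker\bigl(1+r^*+\dots+(r^*)^{q-1}\bigr)
\]
are $\OO$-Hodge substructures of $\Lambda_f$, and
$q\Lambda_f\subset\Lambda'\oplus\Lambda''$. The form \eqref{eForms} is
multiplied by $\varepsilon^{a-b}$ under $r^*$. As $|a-b|\leq2<q$, it is
invariant exactly when $(a,b,c)$ is $(1,1,0)$ or $(0,0,2)$. Therefore
$\Lambda'$ has type $(1,0,1,0)$ and $\Lambda''$ has type $(2,2,0,0)$.
\end{proof}

\begin{proposition}
\label{pDense}
The set $\Sigma$ is dense in the space of binary quintics for the Euclidean
topology.
\end{proposition}

\begin{proof}
Let $U$ be an open ball consisting of nondegenerate binary quintics. We must
show that $U$ meets $\Sigma$. Parallel transport identifies all $\Lambda_f$,
$f\in U$, with a fixed $\OO$-module $\Lambda$, compatibly with the intersection
form $\langle\ ,\ \rangle$.

\medskip

\textbf{Step 1.} The period map
\[
\mathcal P:U\longrightarrow\P(\Lambda_3)\simeq\P^2,\qquad
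f\longmapsto\Lambda_3\cap H^{1,0}(C_f),
\]
is open. This is the case of five equal weights $2/5$ in \cite[\S3]{DM}.
It can also be read off from Griffiths' description \cite{Gr} of the
derivative of the period map. Let $R=\C[x,y,u]/(f_x,f_y,u^4)$ be the Jacobian
ring of $C_f$, and put $R'=\C[x,y]/(f_x,f_y)$. Then $H^{1,0}(C_f)\simeq R_2$
and $H^{0,1}(C_f)\simeq R_7$. Their $\zeta^3$-eigenspaces correspond to
$\C u^2$ and $R'_5u^2$. Up to a nonzero constant, the derivative of
$\mathcal P$ in the direction of a binary quintic $\dot f$ is the map
$u^2\mapsto\dot fu^2$. So $\mathcal P$ is a submersion.

\medskip

\textbf{Step 2.} The element $\theta=(\zeta-\zeta^{-1})^3$ generates the
different of $K$ and satisfies $\overline\theta=-\theta$. The intersection
form is alternating, unimodular and $\sigma$-invariant. Hence
\[
\langle v,w\rangle=\Tr_{K/\Q}\bigl(\theta^{-1}\eta(v,w)\bigr)
\]
for a unique unimodular Hermitian form $\eta:\Lambda\times\Lambda\to\OO$,
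linear in the first variable.

We claim that there is $v^0\in\Lambda$ such that $\eta(v^0,v^0)$ is a unit
modulo $30$. The primes of $\OO$ dividing $30$ are $(2)$, $(3)$ and
$(1-\zeta)$, and each is stable under conjugation. Modulo the first two, $\eta$
is a nondegenerate Hermitian form for the quadratic extensions $\F_{16}/\F_4$
and $\F_{81}/\F_9$. Modulo the third, it is a nondegenerate symmetric form
over $\F_5$. Each of these three forms has a vector of nonzero length. The
claim follows from the Chinese remainder theorem.

\medskip

\textbf{Step 3.} Write $v_k$ for the component in $\Lambda_k$ of a vector
$v\in\Lambda$. In an $\OO$-basis of $\Lambda$, the map $v\mapsto v_3$ is the
embedding $\OO^3\to\C^3$ given by $\zeta\mapsto\zeta^3$. Since $K$ is dense
in $\C$, the points $[w_3]$ with $0\neq w\in\Lambda$ are dense in
$\P(\Lambda_3)$. By Step 1, one of them lies in the open set $\mathcal P(U)$.
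Fix such a $w$ and put
\[
v=v^0+30mw,\qquad m\in\Z .
\]
Then $[v_3]$ tends to $[w_3]$ as $m\to\infty$. For large $m$ we therefore have
$[v_3]=\mathcal P(f)$ for some $f\in U$. Moreover, $\eta(v,v)$ is a unit
modulo $30$.

\medskip

\textbf{Step 4.} We show that this $f$ belongs to $\Sigma$. The vector $v_3$
has type $(1,0)$ by construction. So does $v_1$, because
$\Lambda_1\subset H^{1,0}(C_f)$. Their conjugates $v_2$ and $v_4$ have type
$(0,1)$. Thus $\OO v$ is an $\OO$-Hodge substructure of type $(1,0,1,0)$.

Its orthogonal complement for the intersection form is
\[
v^\perp=\{t\in\Lambda\mid\eta(t,v)=0\},
\]
which is again an $\OO$-Hodge substructure. Since $\eta(v,v)\neq0$, it meets
$\OO v$ in zero, and it has type $(2,2,0,0)$. So
$\OO v\oplus v^\perp\simeq A\oplus B^2$. For every $t\in\Lambda$ we have
\[
\eta(v,v)\,t-\eta(t,v)\,v\in v^\perp .
\]
Hence $\eta(v,v)$ kills the finite module $\Lambda/(\OO v\oplus v^\perp)$,
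whose order is therefore prime to $30$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
The set $\Sigma$ is dense by Proposition \ref{pDense}. Let
$f_1,f_2,f_3\in\Sigma$ and $X=X(f_1,f_2,f_3)$. By Theorem \ref{tRoitman},
$\Tor(X)$ divides $120$. It remains to show that $X$ is $\ell$-trivial for
$\ell=2,3,5$.

Put $f'=\fer$ if $\ell\in\{2,3\}$, and $f'=\dih$ if $\ell=5$. The
hypersurface $X(f',f',f')$ is $\ell$-trivial by Propositions \ref{pFermat} and
\ref{pDihedral}. By Lemma \ref{lExamples}, $f'$ is split at $\ell$. Lemma
\ref{lSplitIsogeny} then provides $\sigma$-equivariant isogenies
$J_{f_j}\to J_{f'}$ of degree prime to $\ell$ for $j=1,2,3$. Three applications
of Proposition \ref{pIsogeny} show in turn that
\[
X(f_1,f',f'),\qquad X(f_1,f_2,f'),\qquad X(f_1,f_2,f_3)
\]
are $\ell$-trivial. Hence $\Tor(X)=1$.

Finally, a smooth quintic of dimension $1\leq n\leq3$ carries a nonzero
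holomorphic $n$-form. It has no decomposition of the diagonal, see
\cite[Lemma~2.2]{To}.
\end{proof}

\begin{remark}
\label{rNumberField}
For $f\in\Sigma$ the Jacobian $J_f$ has complex multiplication. So $J_f$, its
polarization and its endomorphisms are defined over $\overline\Q$. By the
Torelli theorem the same holds for the pair $(C_f,\sigma)$, and hence for $f$
after a linear change of variables. Thus every fourfold in Theorem \ref{tMain}
has a model over a number field. Our proof specifies the forms in $\Sigma$ by
their periods and does not give their coefficients.
\end{remark}

\begin{remark}
\label{rTheta}
The equality $\Lambda_f=\OO v\oplus v^\perp$ never holds, since the theta
divisor of a smooth curve is irreducible. The argument works because Theorem
\ref{tRoitman} leaves only finitely many primes to consider, and the index can
be made prime to all of them.
\end{remark}

\begin{thebibliography}{BBPZ}

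\bibitem[BBPZ]{BBPZ}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang,
\emph{Stable irrationality of quartic hypersurfaces},
arXiv:2611.15702 (2026).

\bibitem[CL]{CL}
A.~Chatzistamatiou and M.~Levine,
\emph{Torsion orders of complete intersections},
Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CT]{CT}
J.-L.~Colliot-Th\'el\`ene,
\emph{$\CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque
diagonales}, Algebr. Geom. \textbf{4} (2017), 597--602.

\bibitem[CTP]{CTP}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka,
\emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[DM]{DM}
P.~Deligne and G.~D.~Mostow,
\emph{Monodromy of hypergeometric functions and non-lattice integral
monodromy}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{63} (1986), 5--89.

\bibitem[Gr]{Gr}
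P.~A.~Griffiths,
\emph{On the periods of certain rational integrals. I, II},
Ann. of Math. (2) \textbf{90} (1969), 460--541.

\bibitem[Ho]{Ho}
J.~Hotchkiss,
\emph{The rationality problem for hypersurfaces of degree at least five},
arXiv:2610.10509 (2026).

\bibitem[dJN]{dJN}
J.~de Jong and R.~Noot,
\emph{Jacobians with complex multiplication},
Arithmetic algebraic geometry (Texel, 1989), Progr. Math. \textbf{89},
Birkh\"auser, 1991, 177--192.

\bibitem[KS]{KS}
B.~Kahn and R.~Sujatha,
\emph{Birational motives, I: pure birational motives},
Ann. K-Theory \textbf{1} (2016), 379--440.

\bibitem[Me]{Me}
A.~Merkurjev,
\emph{Unramified elements in cycle modules},
J. Lond. Math. Soc. (2) \textbf{78} (2008), 51--64.

\bibitem[Mi]{Mi}
J.~S.~Milne,
\emph{Jacobian varieties},
Arithmetic geometry (Storrs, 1984), Springer, 1986, 167--212.

\bibitem[Pu]{Pu}
A.~V.~Pukhlikov,
\emph{Birational isomorphisms of four-dimensional quintics},
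Invent. Math. \textbf{87} (1987), 303--329.

\bibitem[Ro]{Ro}
A.~A.~Roitman,
\emph{Rational equivalence of zero-dimensional cycles},
Mat. Zametki \textbf{28} (1980), 85--90.

\bibitem[SA]{SA}
\emph{Stably $\A^1$-connected varieties that are not $\A^1$-connected},
preprint, arXiv:2612.25123 (2026).

\bibitem[Sch]{Sch}
S.~Schreieder,
\emph{Stably irrational hypersurfaces of small slopes},
J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Sh]{Sh}
G.~Shimura,
\emph{On purely transcendental fields of automorphic functions of several
variables}, Osaka J. Math. \textbf{1} (1964), 1--14.

\bibitem[SK]{SK}
T.~Shioda and T.~Katsura,
\emph{On Fermat varieties},
T\^ohoku Math. J. (2) \textbf{31} (1979), 97--115.

\bibitem[To]{To}
B.~Totaro,
\emph{Hypersurfaces that are not stably rational},
J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[V1]{V1}
C.~Voisin,
\emph{Unirational threefolds with no universal codimension 2 cycle},
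Invent. Math. \textbf{201} (2015), 207--237.

\bibitem[V2]{V2}
C.~Voisin,
\emph{On the universal $\CH_0$ group of cubic hypersurfaces},
J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\end{thebibliography}

\end{document}
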